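# Non-conforming multigrid sampling of constrained lattice fields in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a multigrid Monte Carlo method for the lattice free field in dimension $d\ge2$ with arbitrary convex single-site potentials, including hard walls, box constraints and pinned sites. Classical multigrid samplers use coarse moves that must respect the constraints, and their grid-independent convergence theory does not cover such potentials. Our coarse variables are piecewise constant and are not subject to the constraints. One cycle uses $O(N)$ one-dimensional operations on $N$ sites and contracts relative entropy by a factor that depends only on $d$. For piecewise polynomial potentials we also account for all quadratures and for the cold start. This gives a sample with total variation error $\varepsilon$ in $N\,\mathrm{polylog}(N/\varepsilon)$ real arithmetic operations when the data are polynomially bounded. We apply the method to box-constrained Bayesian inverse problems and to the non-convex $\varphi^4_2$ and $\varphi^4_3$ measures.

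## 1. Introduction

We seek to sample, at a cost nearly proportional to the number of unknowns, from measures of the form
$$\pi(dx)\propto\exp\Big(-\frac12\sum_{i\sim k}(x_i-x_k)^2-\sum_if_i(x_i)\Big)dx .\tag{1.1}$$
The first sum runs over the edges of a periodic grid with $N=n^d$ sites, $d\ge2$, and the functions $f_i:\mathbb R\to(-\infty,\infty]$ are convex. If $f_i$ is linear on an interval and infinite elsewhere, then $\pi$ is a truncated Gaussian Markov field, whose mode solves an obstacle problem. If $f_i$ is finite at one point only, the site is pinned, so Dirichlet conditions on arbitrary sets are included. Other examples are $\ell^1$ penalties and convex quartic interactions.

The Gaussian case is well understood. Local updates suffer from critical slowing down: for the planar free field they need of order $n^2\log n$ sweeps [6]. Goodman and Sokal [8] introduced multigrid Monte Carlo, which removes this effect for Gaussian fields. Kazashi, Müller and Scheichl [12] gave a grid-independent theory that also covers Gaussian posteriors.

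Whether multigrid sampling can do the same for interacting fields has been asked since the method was introduced [8, 17]. Single-site potentials are the recognized obstacle. A classical coarse move shifts all spins in a block at once, and the potentials force this shift to be small; see the analysis in [10] and the experiments in [9]. A single pinned site freezes every block that contains it. General samplers for constrained or composite log-concave measures [13, 15] apply to (1.1), but their step counts grow polynomially with the dimension or the condition number. The subpolynomial query bound in [18] requires a smooth, well-conditioned potential and does not bound the running time. The one-level auxiliary variable method [7, 16], analyzed as in [4], needs about $n^2$ sweeps under Dirichlet conditions. To our knowledge, every earlier bound for the class (1.1) exceeds $N$ by a power of $n$, even for box constraints alone.

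Our starting point is an idea of Drăgănescu and Saraswat [5] for the linear systems of box-constrained optimal control. They traced the suboptimality of earlier preconditioners to the conformity of the coarse spaces. They then used piecewise constant coarse functions that may violate the constraints, and restored the constraints only on returning to the fine grid. Their analysis takes place in an enriched space containing both grids, where a cellwise Poincaré inequality gives constants independent of the active set.

We carry this idea over to sampling, with marginalization in place of their Schur complement. Theorem 4.4 gives a cycle whose convergence rate is independent of the grid and of the potentials. Theorem 4.5 gives a sampler with nearly linear arithmetic cost.

Several other ingredients are borrowed. The Gaussian auxiliary variable comes from [7, 16], and its entropy analysis from the theory of the proximal sampler [4, 14]. Our trees are the support trees of Gremban, Miller and Zagha [11]. Chen, Peng and Wang [3] eliminated trees carrying convex vertex functions to solve a corresponding optimization problem. Spectral gap bounds for inexact Gibbs steps appear in [22]. Repeating the coarse step only at every few levels follows Vassilevski [24].

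Section 2 fixes the setting. Section 3 introduces and analyzes the two-grid sampler, and Section 4 extends it to many grids. Section 5 contains two applications and Section 6 our conclusions. Appendix A treats the one-dimensional computations.

## 2. Problem formulation

Let $\mathbb T_j=(\mathbb Z/2^j\mathbb Z)^d$, $N_j=2^{jd}$, and
$$E_j(x)=x^TLx=\sum_{i\in\mathbb T_j}\sum_{s=1}^d(x_{i+\mathbf e_s}-x_i)^2 .$$
Each pair $(i,s)$ counts as one edge, and $E_0=0$. A **site measure** is either a point mass or a nonzero measure $e^{-f(t)}dt$ with $f$ convex. If $f$ is finite at only one point, we read $e^{-f}dt$ as the point mass there. A **level-$j$ field** with stiffness $\theta>0$ is a probability measure
$$\pi(dx)\propto e^{-\theta E_j(x)/2}\prod_{i\in\mathbb T_j}\mu_i(dx_i),\tag{2.1}$$
where the $\mu_i$ are site measures. We write $D(\cdot\|\cdot)$ for relative entropy and $|\cdot|$ for the Euclidean norm. The letter $g$ always denotes a fresh standard Gaussian vector.

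The contraction results hold for every field (2.1). To count arithmetic operations we take $\theta=1$, $\mu_i=e^{-f_i}dt$, and assume the following.

**Condition 2.1.** There are a fixed integer $p_0\ge2$ and a number $U\ge2$ such that:

**[a]** Each $f_i$ is convex and its domain is a closed interval, possibly unbounded or a point. On this interval it is continuous and has at most $p_0$ polynomial pieces of degree at most $p_0$. All coefficients, breakpoints and finite endpoints are bounded by $U$ in absolute value.

**[b]** There are $m_i\ge0$ with $\sum_im_i=1$ such that each $f_i(t)-m_it^2/2$ is convex.

Part [b] controls the constant mode. It holds if one site is pinned, or if all $f_i$ are $N^{-1}$-strongly convex. We use the real-number model, in which arithmetic, comparisons, elementary functions, and uniform or Gaussian variates have unit cost. Unless stated otherwise, $C$ denotes constants depending only on $d$ and $p_0$.

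A probability measure $p$ satisfies $\mathrm{LSI}(s)$ if $\mathrm{Ent}_p(\phi^2)\le2s\int|\nabla\phi|^2dp$ for all smooth $\phi$. Given $p$ and a matrix $G$, a **Gibbs step** from $u$ forms the observation $\xi=Gu+g$ and then draws a new state from
$$p(du\mid\xi)\propto\exp\big(-\tfrac12|Gu|^2+\xi\cdot Gu\big)\,p(du).\tag{2.2}$$
Let $p_{\rm obs}$ be the law of $\xi$ when $u\sim p$. The next lemma is known. Inequality (2.3) is the forward half of the proof of [4, Theorem 3].

**Lemma 2.2.** *Suppose that the law of $Gu$ under $p$ satisfies $\mathrm{LSI}(s)$. Then, for every probability measure $p'$,*
$$D(p'_{\rm obs}\|p_{\rm obs})\le\frac s{s+1}D(p'\|p).\tag{2.3}$$
*The law $p_t$ after $t\ge1$ Gibbs steps from any point $u_0$ satisfies*
$$D(p_t\|p)\le\Big(\frac s{s+1}\Big)^{t-1}\frac12\int|G(u-u_0)|^2\,p(du).\tag{2.4}$$
*The hypothesis holds if $p\propto e^{-Q/2}m$, where $m$ is a log-concave measure and $Q$ is a quadratic form with $|Gu|^2\le sQ(u)$.*

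*Proof.* Convolve the two laws of $Gu$ with $\mathcal N(0,tI)$, and let $D_t$ be their relative entropy. Log-Sobolev constants add under convolution, so the reference law satisfies $\mathrm{LSI}(s+t)$. By de Bruijn's identity, $-\dot D_t$ is half the relative Fisher information. Hence $\dot D_t\le-D_t/(s+t)$, which gives (2.3).

By data processing, each Gibbs step contracts by the same factor. For the first step, data processing and convexity give
$$D(p_1\|p)\le D(\mathcal N(Gu_0,I)\|p_{\rm obs})\le\tfrac12\int|G(u-u_0)|^2p(du).$$

In the last case, Prékopa's theorem [20] shows that the law of $Gu$ is $e^{-|\zeta|^2/2s}$ times a log-concave measure on an affine subspace. Such a law satisfies $\mathrm{LSI}(s)$, with no smoothness assumption [2]. ∎

## 3. The two-grid sampler

Fix a field (2.1) and an integer $1\le J\le j$. The coarse grid is $\mathbb T_{j-J}$, and we join it to the fine grid by dyadic trees. For $0\le l\le J$, **layer** $l$ is a copy of $\mathbb T_{j-l}$, whose vertices represent cubes of side $2^l$. A vertex $v$ in a layer $l<J$ has the parent $v^+=\lfloor v/2\rfloor$ in layer $l+1$. The operator $P$ maps functions on one layer to the next by averaging over the $2^d$ children.

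The **enriched space** consists of the vectors $u=(u^0,\dots,u^J)$, with $u^l$ defined on layer $l$. Put
$$M=2J+1,\qquad\omega_l=4dM2^{l(d-1)},\qquad\kappa=5dM2^J,$$
and define
$$Q(u)=E_j(u^0)+\sum_{l<J}2^{d-1}\omega_l\,|u^{l+1}-Pu^l|^2,\tag{3.1}$$
$$B(u)=\sum_{l<J}\omega_lS_l(u)+M2^{J(d-1)}E_{j-J}(u^J),\qquad S_l(u)=\sum_{v\in\text{layer }l}(u_v-u_{v^+})^2.\tag{3.2}$$
The enriched measure is
$$\widehat\pi(du)\propto e^{-\theta Q(u)/2}\prod_{i\in\mathbb T_j}\mu_i(du^0_i)\;du^1\cdots du^J .$$
Under $\widehat\pi$ the vector $u^0$ has law $\pi$, and the increments $u^{l+1}-Pu^l$ are independent Gaussians. **Only layer $0$ is subject to the constraints.**

Proposition 3.5 below provides a matrix $G$ with $B(u)=Q(u)+|Gu|^2$. We observe $\xi=\sqrt\theta\,Gu+g$ and put $z=\sqrt\theta\,G^T\xi$. By (2.2),
$$\widehat\pi(du\mid\xi)\propto e^{-\theta B(u)/2+z\cdot u}\prod_i\mu_i(du_i^0)\;du^1\cdots du^J .\tag{3.3}$$
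The fine edges no longer appear, so the trees can be integrated out from the leaves upward. For $v$ in a layer $l<J$ put $w_v=\theta\omega_l$, and define
$$\rho_v(ds)=\begin{cases}e^{z_vs}\mu_v(ds)&\text{in layer }0,\\ \exp\big(z_vs-\sum_{c:\,c^+=v}F_c(s)\big)ds&\text{in layers }1,\dots,J,\end{cases}\tag{3.4}$$
$$F_v(t)=-\log\int e^{-w_v(s-t)^2/2}\rho_v(ds).\tag{3.5}$$
By induction and Prékopa's theorem, each $F_v$ is finite and convex and each $\rho_v$ is a site measure. The law $\pi_\xi$ of $u^J$ under (3.3) is therefore **again a field of the form (2.1)**. It has level $j-J$, stiffness $\theta M2^{J(d-1)}$, and site measures $\rho_v$, $v$ in layer $J$.

**Algorithm 3.1** (two-grid step; input $x$, coarse Markov kernels $K_\xi$).

1. Set $u^0=x$ and $u^{l+1}=Pu^l+(2^{d-1}\theta\omega_l)^{-1/2}g$ for $l=0,\dots,J-1$.
2. Set $\xi=\sqrt\theta\,Gu+g$ and $z=\sqrt\theta\,G^T\xi$.
3. Form (3.4) and (3.5) from the leaves to the roots.
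4. Replace $u^J$ by a draw from $K_\xi(u^J,\cdot)$.
5. For $l=J-1,\dots,0$, draw each $u_v$ in layer $l$ independently from the law proportional to $e^{-w_v(s-u_{v^+})^2/2}\rho_v(ds)$. The output is $u^0$.

Step 5 samples (3.3) conditionally on $u^J$. Its last layer restores the constraints, as the final projection does in the preconditioner of [5].

**Theorem 3.2.** *Suppose that $q\in[0,1]$ and $D(\sigma K_\xi\|\pi_\xi)\le qD(\sigma\|\pi_\xi)$ for all $\xi$ and all laws $\sigma$. If the input of Algorithm 3.1 has law $\nu$, then the law $\nu'$ of the output satisfies*
$$D(\nu'\|\pi)\le\Big(1-\frac{1-q}\kappa\Big)D(\nu\|\pi).$$

The proof follows two preliminary results.

**Remark 3.3.** Taking $\nu=\pi$ shows that $\pi$ is exactly invariant, with no accept–reject step. The constant $\kappa$ does not depend on $j$, $\theta$ or the $\mu_i$. It grows like $J2^J$, whereas the number of unknowns drops by the factor $2^{Jd}$. This gap makes the recursion affordable for $d\ge2$.

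**Lemma 3.4.** *For a function $y$ on $\mathbb T_k$, $k\ge1$, let $W(y)=\sum_v(y_v-(Py)_{v^+})^2$. Then*
$$W(y)\le\tfrac12E_k(y),\qquad E_{k-1}(Py)\le2^{2-d}E_k(y).$$

*Proof.* The children of a vertex form a hypercube $\{0,1\}^d$, whose Laplacian has spectral gap $2$. Summing over these disjoint hypercubes gives the first bound.

The difference $(Py)_{v+\mathbf e_s}-(Py)_v$ is the average of $y_{c+2\mathbf e_s}-y_c$ over the children $c$ of $v$. Its square is at most
$$2^{1-d}\sum_{c^+=v}\big[(y_{c+2\mathbf e_s}-y_{c+\mathbf e_s})^2+(y_{c+\mathbf e_s}-y_c)^2\big].$$
Summation over $v$ and $s$ counts each edge twice, which gives the second bound. ∎

**Proposition 3.5.** *There is an explicit matrix $G$ such that*
$$Q(u)+|Gu|^2=B(u)\le\kappa Q(u).$$
*Both $G$ and $G^T$ can be applied in $O(JN_j)$ operations.*

*Proof.* Let $e$ be a fine edge. If its endpoints lie in one tree, join them by the tree path. Otherwise go up to the root, cross the corresponding coarse edge, and go down. The path has at most $M$ edges. Let $\delta_{e,1},\dots,\delta_{e,M}$ be the increments of $u$ along it, padded with zeros, and let $\bar\delta_e$ be their mean. Their sum is the increment of $u^0$ across $e$, so
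$$M\sum_{e,r}\delta_{e,r}^2=E_j(u^0)+M\sum_{e,r}(\delta_{e,r}-\bar\delta_e)^2.\tag{3.6}$$

The tree edge above a vertex in layer $l$ is used by the $2d\,2^{l(d-1)}$ fine edges with exactly one endpoint in its cube. If $J<j$, each coarse edge is used $2^{J(d-1)}$ times. If $J=j$, the coarse term of $B$ vanishes. The left side of (3.6) thus equals $B(u)-\frac12\sum_l\omega_lS_l(u)$. By orthogonality,
$$S_l(u)=2^d|u^{l+1}-Pu^l|^2+W(u^l).\tag{3.7}$$
It follows that
$$B(u)-Q(u)=M\sum_{e,r}(\delta_{e,r}-\bar\delta_e)^2+\frac12\sum_{l<J}\omega_lW(u^l).$$
This sum of squares defines $G$ and gives the operation count.

For the upper bound, let $a_l^2=2^{d-1}\omega_l|u^{l+1}-Pu^l|^2$ and $b_l^2=2^{l(d-2)}E_{j-l}(u^l)$, with $a_l,b_l\ge0$. Then $Q=b_0^2+\sum_la_l^2$. The triangle inequality, Lemma 3.4 and the bound $E_k(y)\le4d|y|^2$ give
$$b_{l+1}\le b_l+(M2^{l+1})^{-1/2}a_l .$$
By the Cauchy–Schwarz inequality, $b_l^2\le2Q$ for every $l$. Using (3.7) and Lemma 3.4 again,
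$$B\le\sum_{l<J}\big(2a_l^2+2dM2^lb_l^2\big)+M2^Jb_J^2\le\big(2+4dM(2^J-1)+2M2^J\big)Q\le\kappa Q.\qquad∎$$

*Proof of Theorem 3.2.* Assume that $D_0=D(\nu\|\pi)$ is finite. Compare the law of $(u,\xi)$ after step 2 with the law obtained from the input $\pi$. Both arise by applying the same kernel, which retains $x=u^0$. Their relative entropy is therefore $D_0$.

Let $D_1$ be the relative entropy of the two $\xi$-marginals. By Proposition 3.5, Lemma 2.2 applies to $\widehat\pi$ and $\sqrt\theta\,G$ with $s=\kappa-1$. Hence $D_1\le(1-1/\kappa)D_0$.

Let $\sigma_\xi$ be the conditional law of $u^J$ given $\xi$ when the input has law $\nu$. The chain rule and data processing give $\mathbb E\,D(\sigma_\xi\|\pi_\xi)\le D_0-D_1$. After step 4, the relative entropy of $(\xi,u^J)$ with respect to its law under $\widehat\pi$ is
$$D_1+\mathbb E\,D(\sigma_\xi K_\xi\|\pi_\xi)\le D_1+q(D_0-D_1)\le\Big(1-\frac{1-q}\kappa\Big)D_0 .$$
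Step 5 is a kernel in $(\xi,u^J)$ that maps this reference law to $\pi$. Data processing finishes the proof. ∎

## 4. The multigrid sampler

Since $\pi_\xi$ is again a field, step 4 can be performed recursively. We give two versions of the recursion. The first is an exact Markov chain. The second confines all variables to intervals, so that the functions $F_v$ can be tabulated.

### 4.1. Construction and complexity

Let $\kappa_*=105d\cdot2^{10}$ be the value of $\kappa$ for $J=10$, and let $\gamma=2\kappa_*$.

**Algorithm 4.1** (cycle at level $j$).

1. If $j=0$, draw the single variable from $\pi$.
2. Otherwise run Algorithm 3.1 with $J=\min(10,j)$, where $K_\xi$ consists of $\gamma$ cycles for $\pi_\xi$.

A *one-dimensional operation* is an arithmetic operation, the formation of one $\rho_v$ or one $F_v$, or the draw of one real variable. The number $c_j$ of such operations in a cycle satisfies $c_j\le CN_j+\gamma c_{j-10}$ for $j\ge10$. Since $\gamma2^{-10d}\le420/1024<\frac12$, we have $c_j=O(N_j)$.

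For the second version assume Condition 2.1. Let $j\ge1$, $N=N_j$ and $0<\varepsilon<1$. With a sufficiently large constant $C_0$, choose
$$\Lambda=\lceil C_0\log^2(NU/\varepsilon)\rceil,\qquad\Lambda^3\le2^J<2\Lambda^3,\qquad T=3\kappa\Lambda+1,\qquad R_k=(3+k)\Lambda .$$
Here $\kappa$ belongs to this value of $J$. Calls at recursion depth $k$ have level $j_k=\max(j-kJ,0)$.

**Algorithm 4.2** (depth $k$; input: a level-$j_k$ field with site measures supported in $[-R_k,R_k]$).

1. If $j_k=0$, draw the single variable and return it.
2. Form the enriched measure with $\min(J,j_k)$ in place of $J$. Condition it on all variables outside layer $0$ lying in $[-R_{k+1},R_{k+1}]$. This restricts the corresponding measures (3.4) to that interval.
3. Set $u=0$ and repeat steps 2–5 of Algorithm 3.1 a total of $T$ times. In step 4, obtain $u^J$ by a call at depth $k+1$ for $\pi_\xi$.
4. Return $u^0$.

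It remains to center the intervals. Let $x^*$ be the minimizer of $H(x)=\frac12E_j(x)+\sum_if_i(x_i)$, and let $\pi^\tau\propto e^{-H/\tau^2}$ for $\tau\ge1$. For $c\in\mathbb R^N$, the substitution $x=c+\tau x'$ turns $\pi^\tau$ into the field with stiffness $1$ and potentials
$$f_i^{c,\tau}(t)=\tau^{-2}f_i(c_i+\tau t)+\tau^{-1}(Lc)_i\,t .$$

**Algorithm 4.3** (cooling).

1. Set $c=0$. Let $\tau$ be the least power of two exceeding the bound $(NU)^C$ of Lemma 4.6.
2. Restrict the potentials $f_i^{c,\tau}$ to $[-3\Lambda,3\Lambda]$ and draw $x'$ by Algorithm 4.2 at depth $0$. If a restricted site measure is zero, stop with an arbitrary output.
3. Replace $c$ by $c+\tau x'$. If $\tau=1$, return $c$. Otherwise halve $\tau$ and go to step 2.

Appendix A shows that each $F_v$ can be tabulated, and each variable drawn, in $\Lambda^C\sqrt{w_v}$ operations. Put $\Theta=M2^{J(d-1)}$. A nonterminal call at depth $k$ has stiffness $\Theta^k$, has $2^{-Jdk}N$ sites, and uses weights $w_v\le4d\,\Theta^{k+1}$. There are $T^k$ such calls. A terminal draw is charged to the iteration that requests it. One call at depth $0$ therefore costs at most
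$$\Lambda^CN\sum_{k\ge0}\big(T\,2^{-Jd}\Theta^{1/2}\big)^k\le2\Lambda^CN.\tag{4.1}$$
Indeed, $M=O(\log\Lambda)$, so for large $C_0$
$$T\,2^{-Jd}\Theta^{1/2}\le16dM^{3/2}\Lambda\,2^{-J(d-1)/2}\le16dM^{3/2}\Lambda^{-1/2}\le\tfrac12 .$$

### 4.2. Analysis

**Theorem 4.4.** *Let $d\ge2$ and $q=1-1/(2\kappa_*)$. For every field (2.1), the kernel $K$ of Algorithm 4.1 uses $O(N_j)$ one-dimensional operations and satisfies*
$$D(\nu K\|\pi)\le q\,D(\nu\|\pi)\qquad\text{for all }\nu .$$
*The stationary chain $(X_t)$ satisfies $|\mathrm{Cov}(\phi(X_0),\phi(X_t))|\le q^{t/2}\,\mathrm{Var}_\pi\phi$ for all $\phi\in L^2(\pi)$.*

*Proof.* We use induction on $j$, over all fields at once. Level $0$ is exact. At higher levels the $\gamma$ coarse cycles contract by $q^\gamma\le e^{-1}<\frac12$. Since $\kappa\le\kappa_*$, Theorem 3.2 gives the factor $q$.

Now take $\nu=(1+\epsilon\phi)\pi$ with $\phi$ bounded and of mean zero, and let $\epsilon\to0$. This gives $\|K^*\phi\|^2\le q\|\phi\|^2$ in $L^2(\pi)$, and the covariance bound follows by density. ∎

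Our main result bounds the full arithmetic cost.

**Theorem 4.5.** *Let $d\ge2$ and assume Condition 2.1. Algorithm 4.3, implemented as in Appendix A, returns a vector whose law is within total variation distance $\varepsilon$ of $\pi$. It uses at most $CN\log^C(NU/\varepsilon)$ operations.*

The proof requires a localization estimate that is uniform in the potentials.

**Lemma 4.6.** *We have $\|x^*\|_\infty\le(NU)^C$, and for all $\tau\ge1$*
$$\pi^\tau\big(\|x-x^*\|_\infty>\tau\Lambda\big)\le e^{-\Lambda}.$$

*Proof.* Let $A=L+\mathrm{diag}(m_i)$. Telescoping along the dyadic ancestors of a site and using Lemma 3.4 gives $|x_i-P^jx|\le j(E_j(x)/2)^{1/2}$. Hence $x_i^2\le4j^2E_j(x)+2x_k^2$ for all sites $i,k$. Averaging over $k$ with weights $m_k$ gives
$$\|x\|_\infty^2\le\Gamma\,x^TAx,\qquad\Gamma=4j^2 .\tag{4.2}$$
Thus $A$ is positive definite, $x^*$ exists and is unique, and $(A^{-1})_{ii}\le\Gamma$.

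Choose a feasible $x^0$ with $\|x^0\|_\infty\le U$. There $H$ has a subgradient $\zeta$ with $\|\zeta\|_\infty\le CU^{p_0}$. Strong convexity gives $(x^0-x^*)^TA(x^0-x^*)\le\zeta\cdot(x^0-x^*)$. By (4.2), $\|x^0-x^*\|_\infty\le\Gamma\|\zeta\|_1$, which proves the first claim.

For the second claim we use a comparison familiar from the study of entropic repulsion. The vector $y=(x-x^*)/\tau$ has density
$$p_1(y)\propto\phi(y)\prod_ie^{-h_i(y_i)},\qquad\phi(y)=e^{-y^TAy/2},$$
where $h_i(t)=f_i^{x^*,\tau}(t)-m_it^2/2$. Each $h_i$ is convex, and it is minimal at $0$ by the optimality of $x^*$. At a pinned site we let $h_i$ be zero on $[-s,s]$ and infinite elsewhere, and send $s\to0$ at the end.

Let $p_2$ be the density of $\mathcal N(\frac\Lambda2\mathbf 1,A^{-1})$ conditioned on all coordinates being nonnegative. Since $A\mathbf 1=m$, we have $p_2(y)\propto\phi(y)e^{\Lambda m\cdot y/2}1_{y\ge0}$. We claim that
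$$p_2(y\vee y')\,p_1(y\wedge y')\ge p_2(y)\,p_1(y').$$
It suffices to consider $y\ge0$. The factor $\phi$ satisfies this inequality because $A$ has nonpositive off-diagonal entries. The exponential factor is increasing. Finally $h_i(y_i\wedge y_i')\le h_i(y_i')$, because $h_i$ is nondecreasing on $[0,\infty)$.

By the Holley–Preston theorem [21], this inequality implies that $p_2$ stochastically dominates $p_1$. For large $C_0$ we have $\Lambda\ge16\Gamma$. With $Z\sim\mathcal N(0,A^{-1})$ we obtain
$$p_1\big(\max_iy_i>\Lambda\big)\le\frac{\mathbb P(\max_iZ_i>\Lambda/2)}{\mathbb P(\min_iZ_i\ge-\Lambda/2)}\le2Ne^{-\Lambda^2/8\Gamma}\le\tfrac12e^{-\Lambda}.$$
The same argument applies to $-y$. ∎

*Proof of Theorem 4.5.* Suppose first that all one-dimensional operations are exact. Consider a nonterminal call of Algorithm 4.2 at depth $k$, and suppose that its recursive calls return exact samples.

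Under $\widehat\pi$, each variable outside layer $0$ is an average of entries of $u^0$ plus a centered Gaussian of variance at most $1$. The conditioning in step 2 therefore changes $\widehat\pi$ by at most $2Ne^{-\Lambda^2/2}\le e^{-\Lambda}$ in total variation.

The conditioning preserves log-concavity, so Lemma 2.2 applies to the conditioned measure with $s=\kappa-1$. Step 3 performs $T$ Gibbs steps for this measure. On its support,
$$\Theta^k|Gu|^2\le\Theta^kB(u)\le CM\,\Theta^k2^{-Jdk}NR_{k+1}^2\le e^\Lambda ,$$
because $\Theta\le2^{Jd}$ and $R_{k+1}\le\Lambda^2$. By (2.4) the final relative entropy is at most $e^{-2\Lambda}$. By Pinsker's inequality, the call has total error at most $2e^{-\Lambda}$.

Let $\epsilon_k$ be the largest error at depth $k$ over all admissible inputs, now with the actual recursive calls. Coupling those calls with exact samples gives $\epsilon_k\le2e^{-\Lambda}+T\epsilon_{k+1}$. So $\epsilon_0$ is at most $2e^{-\Lambda}$ times the number of calls, and (4.1) gives $\epsilon_0\le N\Lambda^Ce^{-\Lambda}$.

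Algorithm 4.3 has at most $\Lambda$ stages. Call a stage good if it starts with $\|c-x^*\|_\infty\le2\tau\Lambda$. The first stage is good. In a good stage, Lemma 4.6 shows that the restriction to $[-3\Lambda,3\Lambda]$ changes the field by at most $e^{-\Lambda}$. The law of the new $c$ is thus within $\epsilon_0+e^{-\Lambda}$ of $\pi^\tau$. By Lemma 4.6 again, the next stage is good except with probability $\epsilon_0+2e^{-\Lambda}$. Since $\pi^1=\pi$, the output has error at most $\Lambda(\epsilon_0+2e^{-\Lambda})$.

Finally we replace the exact operations by those of Proposition A.3, and stop if any standard Gaussian variate exceeds $\Lambda$ in absolute value. There are at most $N\Lambda^C$ draws. Given the same history, each is within $e^{-\Lambda/3}$ of its exact counterpart. Coupling the two runs bounds the total error by $N\Lambda^Ce^{-\Lambda/3}$. The exponent $C$ does not depend on $C_0$, so this is at most $\varepsilon$ for large $C_0$. The cost follows from (4.1). ∎

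## 5. Applications

In both applications an outer Gibbs chain reduces the target to fields that satisfy Condition 2.1.

### 5.1. Variable coefficients and box-constrained inverse problems

Let $L_D$ be the Dirichlet Laplacian on $\{1,\dots,n-1\}^d$, with $n=2^j$ and $N=n^d$. It arises from $E_j$ by pinning to $0$ every site that has a zero coordinate.

**Corollary 5.1.** *Let $A$ be a symmetric matrix, possibly dense, with $aL_D\preceq A\preceq\frac12L_D$ for some $a>0$. Let the $f_i$ satisfy Condition 2.1[a]. Then*
$$\pi_A(dx)\propto\exp\Big(-\tfrac12x^TAx-\sum_if_i(x_i)\Big)dx$$
*can be sampled with total variation error $\varepsilon$ using $Ca^{-1}\log^CX$ products with $A$ and $Ca^{-1}N\log^CX$ further operations, where $X=NU/(a\varepsilon)$.*

*Proof.* Take $G=(L_D-A)^{1/2}$, so that Lemma 2.2 applies with $s=1/a$. The measure (2.2) is the Dirichlet field with potentials $f_i(t)-z_it$, where $z=G\xi$. Given the current state $x$, the vector $z$ has law $\mathcal N((L_D-A)x,\,L_D-A)$.

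Start from a feasible $x^0$ with $\|x^0\|_\infty\le U$. The measure $\pi_A$ is $(a/N)$-strongly log-concave. Its mode is therefore within $X^C$ of $x^0$, and its second moment about the mode is at most $N^2/a$. By (2.4), every subsequent iterate has relative entropy at most $X^C$, and $T'=\lceil Ca^{-1}\log X\rceil$ steps give error at most $\varepsilon/4$.

The inequality $\mathrm{LSI}(s)$ implies the transport inequality $W_2^2\le2sD$ [19]. Hence all iterates have second moments at most $X^C$. By Markov's inequality, all the vectors $z$ are bounded by $X^C$ except with probability $\varepsilon/4$, and we stop if this bound fails. Theorem 4.5 then performs each draw from (2.2) with error $\varepsilon/(4T')$.

To generate the noise in $z$, note that $S=I-L_D^{-1/2}AL_D^{-1/2}$ has its spectrum in $[\frac12,1]$. Let $p$ be the Taylor polynomial of degree $k$ of the square root at $1$, and use $L_D^{1/2}p(S)g$. Its covariance has relative error $O(2^{-k})$, so its law has total variation error $O(\sqrt N2^{-k})$. A degree $k=O(\log X)$ makes this at most $\varepsilon/(4T')$. Powers of $L_D$ are applied by the fast sine transform. ∎

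After rescaling $x$, the corollary covers every matrix that is spectrally equivalent to $L_D$. This includes standard discretizations of uniformly elliptic operators with rough coefficients. It also covers the posterior
$$\exp\Big(-\tfrac12|\mathcal Kx-y|^2-\tfrac\beta2x^TL_Dx\Big)\quad\text{restricted to a box},$$
for any forward operator with $|\mathcal Kx|^2\le C_{\mathcal K}\,x^TL_Dx$. In that case $a=\beta/(2\beta+2C_{\mathcal K})$.

### 5.2. The $\varphi^4$ measures in two and three dimensions

Let $d\in\{2,3\}$, $\lambda>0$ and $r\in\mathbb R$. Consider a torus with lattice spacing $h\le1$ and side length $2^jh\ge1$. In the variables $x=h^{(d-2)/2}\varphi$, the $\varphi^4_d$ measure is (1.1) with
$$f_i(t)=\tfrac\lambda4h^{4-d}t^4+\tfrac12h^2(r+a_h)t^2 .$$
Here $a_h$ is the counterterm of [1], with reference mass $1$. It tends to $-\infty$ as $h\to0$, so these potentials are not convex on fine grids. It is $O(1+\log h^{-1})$ for $d=2$ and $O(h^{-1})$ for $d=3$.

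Bauerschmidt and Dagallier [1, Theorem 1.1(i)] prove the following. If the susceptibility $h^d\sum_i\langle\varphi_0\varphi_i\rangle$ is at most $\bar\chi$, then the law of $x$ satisfies $\mathrm{LSI}(s_0h^{-2})$, where $s_0$ depends only on $(\lambda,r,\bar\chi)$. The susceptibility is bounded for all parameters in a fixed volume, and uniformly in the volume throughout the high temperature phase [1].

**Corollary 5.2.** *If the susceptibility is at most $\bar\chi$, the lattice $\varphi^4_2$ measure can be sampled with total variation error $\varepsilon$ in $CN\log^C(N/\varepsilon)$ operations. For $\varphi_3^4$ the bound is $Ch^{-1}N\log^C(N/\varepsilon)$. The constants depend only on $(\lambda,r,\bar\chi)$.*

*Proof.* Let $b=1+|r+a_h|$ and $G=h\sqrt b\,I$. The law of $Gx$ satisfies $\mathrm{LSI}(bs_0)$. The measure (2.2) has potentials $f_i(t)+\frac12bh^2t^2-z_it$, with $z=G\xi$. These are $h^2$-strongly convex, and $Nh^2\ge1$, so Condition 2.1[b] holds.

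Start from $x=0$. By symmetry and the Poincaré inequality, $\int|Gx|^2d\pi\le bs_0N$. By (2.4), $Cb\log(N/\varepsilon)$ Gibbs steps suffice. As in Corollary 5.1, the vectors $z$ are bounded by $(N/\varepsilon)^C$ except with probability $\varepsilon/4$, and Theorem 4.5 implements each step. The bounds on $a_h$ and the inequality $h^{-1}\le2^j$ complete the proof. ∎

## 6. Conclusions

Non-conforming coarse variables remove critical slowing down for the lattice free field with arbitrary convex single-site potentials, in every dimension $d\ge2$. The rate is independent of the constraints because the only geometric estimate, Proposition 3.5, does not involve them. For piecewise polynomial potentials the total cost is optimal up to logarithmic factors.

These are complexity results in the real-number model. The constants are large and have not been optimized, and we make no claim about practical performance. The results concern a new chain, so they give no rate for the original algorithm of [8]. They also do not cover double-well potentials at a phase transition. Nearly linear time sampling on arbitrary weighted graphs, and for $\varphi^4_3$, is left open.

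## Appendix A. The one-dimensional computations

Throughout, $\Lambda$ is a sufficiently large integer. By a *panel* we mean an interval. Its *disc* is the complex disc with the same midpoint and radius four times its length. We use the following fact [23, Theorems 8.2 and 15.2]. If a function is holomorphic and bounded by $1$ in the disc, its interpolant at $\Lambda+1$ Chebyshev points has error at most $e^{-\Lambda}$ on the panel. Errors in the nodal values are amplified by at most $\Lambda$.

**Lemma A.1.** *Let $\rho$ be a site measure supported in $[-R,R]$, and let $F(t)=-\log\int e^{-w(s-t)^2/2}\rho(ds)$. Then $|F'|\le2wR$ on $[-R,R]$. Moreover $F$ extends holomorphically to the strip $|\mathrm{Im}\,t|\le1/(4\sqrt w)$, where $|F''|\le33w$.*

*Proof.* Fix a real $t$, and let $X$ have law proportional to $e^{-w(s-t)^2/2}\rho(ds)$. Then $F'(t)=w(t-\mathbb EX)$, which gives the first bound. With $Y=\sqrt w(X-\mathbb EX)$,
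$$F(t+\zeta)=F(t)+F'(t)\zeta+\tfrac12w\zeta^2-\log\mathbb Ee^{\sqrt w\zeta Y}.$$
The variable $Y$ is centered and satisfies $\mathrm{LSI}(1)$. Herbst's argument gives $\mathbb Ee^{aY}\le e^{a^2/2}$ for real $a$. For complex $a$ with $|a|\le\frac12$ it follows that
$$|\mathbb Ee^{aY}-1|\le2\,\mathbb E\big(\cosh(|a|Y)-1\big)\le2(e^{1/8}-1)<\tfrac12 .$$
The logarithm above is therefore holomorphic and bounded by $1$ for $|\zeta|\le1/(2\sqrt w)$. Cauchy's estimate completes the proof. ∎

**Lemma A.2.** *Let $V$ be convex on $[\alpha,\beta]$, with $(\beta-\alpha)|V'|\le e^\Lambda$ there. Assume one of the following.*

*(i) $V$ is a polynomial of degree at most $p_0$.*

*(ii) $V$ is holomorphic with $|V''|\le Cw$ in the strip $|\mathrm{Im}\,t|\le1/(4\sqrt w)$, and either $V''\ge w$ on $[\alpha,\beta]$ or $w(\beta-\alpha)^2\le1$.*

*Suppose that $V$ can be evaluated with error at most $\eta\in[e^{-\Lambda},e^{-\Lambda/2}]$. Then $\Lambda^C$ operations and evaluations suffice to compute $\log\int_\alpha^\beta e^{-V}$ with error $C\Lambda\eta$. They also suffice to sample the density proportional to $e^{-V}$ with total variation error $C\Lambda\eta$.*

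*Proof.* Start with $I=[\alpha,\beta]$, and let $t_1<t_2<t_3$ divide $I$ into quarters. If the computed value at $t_1$ exceeds that at $t_2$ by more than $\Lambda+2$, delete the left quarter. Otherwise apply the same test to $t_3$ and the right quarter. Repeat until neither test succeeds. A deletion requires $|I|\sup|V'|>\Lambda$, so there are $O(\Lambda)$ rounds.

By convexity, $I$ always contains the set $\{V\le\min V+\Lambda\}$. On each side of the minimizer, compare $V$ with its chord up to the end of this set. The chord lies above $V$ inside the set, and its extension lies below $V$ outside. Hence the relative mass outside $I$ is at most $2e^{-\Lambda}$.

At termination, $V(t_1)$ and $V(t_3)$ are at most $V(t_2)+\Lambda+4$. Convexity gives $|V'(t_2)|\le4(\Lambda+4)/|I|$, and $|V-V(t_2)|\le\Lambda+4$ on $[t_1,t_3]$. We claim that
$$|V'|\le C\Lambda/|I|\quad\text{within complex distance }|I|/(C\Lambda)\text{ of }I .$$
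In case (i) this follows from the equivalence of norms on polynomials of bounded degree. In case (ii) we have $w|I|^2\le C\Lambda$, either by assumption or by taking the second difference at $t_2$. The neighborhood then lies in the strip, and integrating $V''$ from $t_2$ proves the claim.

Divide $I$ into $O(\Lambda)$ equal panels such that, on each disc, $V$ differs from its value at the center by at most $1$. Integrating the Chebyshev interpolant of $e^{-V}$ gives each panel mass with relative error $C\Lambda\eta$. To sample, choose a panel according to these masses and use rejection sampling with uniform proposals. The acceptance probability is bounded below by a constant, so $C\Lambda$ trials all fail with probability at most $e^{-\Lambda}$. ∎

**Proposition A.3.** *Consider a run of Algorithm 4.3 in which all standard Gaussian variates are bounded by $\Lambda$ in absolute value. Each $F_v$ can be tabulated in $\Lambda^C\sqrt{w_v}$ operations. With these tables, each draw in step 5 of Algorithm 3.1 costs $\Lambda^C$ operations. A terminal draw costs $\Lambda^C\sqrt w$ operations, where $w$ is the weight of the children of the terminal site. Every draw has total variation error at most $e^{-\Lambda/3}$.*

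*Proof.* At any moment, the trees of the active calls stack into a dyadic forest of height at most $j$. The roots of one call are the leaves of the next, and their linear terms add. The weights do not decrease from child to parent, within a call or between calls. All variables lie in $[-\Lambda^2,\Lambda^2]$. All weights, linear terms and polynomial coefficients are bounded by $(NU\Lambda)^C$. Together with Lemma A.1, this gives the slope hypothesis of Lemma A.2 for large $C_0$.

Divide $[-\Lambda^2,\Lambda^2]$ into $O(\Lambda^2\sqrt{w_v})$ panels of length at most $1/(16\sqrt{w_v})$, and store the Chebyshev interpolant of $F_v$ on each. By Lemma A.1, $F_v$ differs from an affine function by $O(1)$ on each disc. The interpolation error is thus $O(e^{-\Lambda})$.

A nodal value $F_v(t)$ requires the integral (3.5). At a pinned finest site it is explicit. At any other finest site we apply Lemma A.2(i) to each polynomial piece. Higher in the forest the exponent is
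$$V(s)=\tfrac12w_v(s-t)^2+\sum_{c^+=v}F_c(s)+(\text{a linear function of }s).$$
It satisfies $V''\ge w_v$. Since $w_c\le w_v$, Lemma A.1 shows that it satisfies Lemma A.2(ii) with $w=w_v$. We evaluate it from the tables of the children.

Let $\eta_l\ge e^{-\Lambda}$ bound the errors of the tables at height $l$. We may take $\eta_0=C\Lambda^2e^{-\Lambda}$ and $\eta_{l+1}=C\Lambda^2\eta_l$. Since $j\le\sqrt\Lambda$,
$$2^d\eta_l\le2^d(C\Lambda^2)^je^{-\Lambda}\le e^{-\Lambda/2}\qquad(l<j),$$
so Lemma A.2 applies at every height. Each iteration rebuilds its tables from those below, so table errors do not accumulate over iterations.

The draws in step 5 involve the same exponents $V$. At a finest site we first choose a polynomial piece according to its computed mass. For a terminal draw, divide the interval into pieces of length at most $w^{-1/2}$, apply the second alternative of Lemma A.2(ii) to each, and choose a piece in the same way. In all cases the error is at most $C\Lambda e^{-\Lambda/2}\le e^{-\Lambda/3}$. ∎
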